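\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cut}{\operatorname{cut}}

\begin{document}
\title{Classifying the equilibrium states of spin systems and colorings
on high-dimensional lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the periodic equilibrium states of every nearest-neighbor spin
system on $\Z^d$ for all sufficiently large $d$. They are the mixtures of
finitely many extremal states, each following its own dominant pattern.
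This answers a question of Engbers and Galvin, which Peled and Spinka had
answered when all dominant patterns are related by symmetry.
For proper $q$-colorings we obtain the full list of maximal-entropy states
when $d\ge Cq\ln q$, in place of $d\ge Cq^{10}\ln^2q$. This is optimal up to
the logarithm. The proof builds on the ground clusters and the polymer model
that Liao, Lin, Lu and Mao used for counting on random regular bipartite graphs.
\end{abstract}
\maketitle

\section{Introduction}

Listing the phases of a lattice model is a basic problem of statistical
mechanics. A \emph{spin system} consists of spins $[q]=\{1,\dots,q\}$,
activities $\lambda_i>0$ and a symmetric nonnegative matrix $A$. We normalize
so that $\sum_i\lambda_i=1$ and $\max_{i,j}A_{ij}=1$. A configuration $\sigma$
on a finite graph has weight
\[
 \wt(\sigma)=\prod_v\lambda_{\sigma_v}\prod_{\text{edges }uv}A_{\sigma_u\sigma_v}.
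\]
Independent sets, colorings, weighted graph homomorphisms and Potts models all
have this form. The phases on $\Z^d$ are the \emph{equilibrium states}, that
is, the periodic Gibbs states of maximal pressure.

In this paper we determine their structure when $d$ is large. For
$Y\subseteq[q]$, write $\lambda(Y)=\sum_{j\in Y}\lambda_j$ and
$Y^\perp=\{i:A_{ij}=1\text{ for all }j\in Y\}$. A \emph{pattern} is a pair
$P=(X,Y)$ with $X=Y^\perp$ and $Y=X^\perp$. A vertex \emph{follows} $P$ if it
is even and has a spin in $X$, or is odd and has a spin in $Y$. Let
$\omega_P=\lambda(X)\lambda(Y)$ and $\omega=\max_P\omega_P$. The patterns
attaining the maximum are \emph{dominant}. Two patterns are \emph{equivalent}
if a permutation of the spins preserving $\lambda$ and $A$ takes one to the
other, possibly after exchanging $X$ and $Y$.

Engbers and Galvin \cite{EG} proved that a random weighted homomorphism from an
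even torus of fixed side and large dimension mostly follows one dominant
pattern, and Jenssen and Keevash \cite{JK} found the precise asymptotics.
Engbers and Galvin asked for long-range order, and for information on the Gibbs
states, on $\Z^d$ itself \cite[Section 6.3]{EG}. Long-range order was proved
for independent sets in \cite{GK} and for $3$-colorings in \cite{Pel,GKRS}.
The most general result is due to Peled and Spinka \cite{PS20}, who classified
the equilibrium states in high dimension provided that all dominant patterns
are equivalent.

This assumption excludes systems in which phases of different kinds compete.
We remove it. Let $\lambda_*=\min_i\lambda_i$, and let $e^{-\beta}$ be the
largest entry of $A$ below $1$, with $\beta=\infty$ if $A$ is a $0$--$1$
matrix. Put
\[
 \kappa=\min\bigl\{\lambda_*d,\sqrt{\lambda_*\beta d}\bigr\},\qquad \eps=d^{-10}.
\]
Call $P$ a \emph{ground pattern} if $\omega_P\ge e^{-\eps}\omega$. To each
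ground pattern we attach a free energy $f_P$, given by the finite sum
\eqref{eq:f} below.

\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$ with the following property. For every
spin system and every $d\ge2$ with $\kappa\ge C\ln d$, there are a nonempty set
$\cS$ of ground patterns and distinct extremal Gibbs states $\mu_P$,
$P\in\cS$, such that:
\begin{enumerate}[label=\alph*)]
\item The equilibrium states on $\Z^d$ are exactly the mixtures of the $\mu_P$.
\item The state $\mu_P$ is invariant under all parity-preserving automorphisms
of $\Z^d$. Under it, each vertex follows $P$ with probability at least
$1-e^{-c\kappa}$.
\item The set $\cS$ is a union of equivalence classes. The pressure, and $f_P$
for every $P\in\cS$, are within $d^{-d}$ of the maximum of $f_Q$ over ground
patterns $Q$.
\end{enumerate}
\end{theorem}

For any fixed spin system and all sufficiently large $d$, the hypothesis holds
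and the ground patterns are exactly the dominant ones.

The theorem is also new for symmetric systems, of which proper $q$-colorings
are the main example. Their equilibrium states are the Gibbs states of maximal
entropy. Peled and Spinka \cite{PS23} classified these for
$d\ge Cq^{10}\ln^2q$, with deviation probability
$\exp(-d/(q^3(q+\ln d)))$, and left the correct power of $q$ open.

\begin{theorem}\label{thm:col}
There are absolute constants $C,c>0$ such that for $q\ge3$ and
$d\ge Cq\ln q$, the periodic maximal-entropy Gibbs states of proper
$q$-colorings of $\Z^d$ are the mixtures of distinct extremal states $\mu_X$,
one for each $X\subseteq[q]$ with
$|X|\in\{\lfloor q/2\rfloor,\lceil q/2\rceil\}$. Under $\mu_X$, each vertex
follows $(X,[q]\setminus X)$ with probability at least $1-e^{-cd/q}$.
\end{theorem}

The Gibbs state is unique for $q>4d$ \cite{SS}, so the condition on $d$ is
optimal up to a factor $O(\ln q)$.

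To illustrate the case without symmetry, consider the Widom--Rowlinson model
with $k$ particle types. Its spins are $0,1,\dots,k$, with activities
proportional to $1,z,\dots,z$, and distinct nonzero spins may not be adjacent.
It has two \emph{crystal} patterns, in which one sublattice is empty, and $k$
\emph{demixed} patterns $(\{0,i\},\{0,i\})$. Transitions between such phases
were established for large $k$ on the square lattice in \cite{GZ}.

\begin{theorem}\label{thm:WR}
Fix $k\ge3$ and let $d$ be sufficiently large. At $z=k-2$ all $k+2$ patterns
are dominant, but only the two crystal patterns have equilibrium states. There
is $z_d>k-2$, tending to $k-2$ as $d\to\infty$, at which there are exactly
$k+2$ extremal equilibrium states.
\end{theorem}

\subsection{Our Technique}
Liao, Lin, Lu and Mao \cite{LLLM}, extending \cite{JKP}, expanded a partition
function around \emph{ground clusters} instead of ground states. A ground
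cluster is the product family of all configurations that follow a pattern.
They first show that almost all the weight lies near a ground cluster. They
then join deviating vertices at distance at most two into polymers, which makes
the weight factorize exactly. This was extended to general spin systems on
expanders in \cite{GGS}.

The lattice $\Z^d$ is not an expander. A large polymer can be a droplet of a
competing cluster with slightly higher free energy, and then the expansion
diverges. We therefore carry out both steps of \cite{LLLM} on the torus of side
$2d^2$, where the boundary of a droplet always costs more than its interior
gains. The main new estimate is Lemma~\ref{lem:moment}. It bounds an
exponential moment of the boundary size, for an arbitrary spin system, with an
error proportional only to the region in which deviations are allowed. It
therefore applies to a single polymer as well as to the whole torus.

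The expansion compares the partition function of this torus with the pressure
of $\Z^d$ very precisely. A chessboard estimate then shows that deviations are
rare in \emph{every} equilibrium state. No step maps one phase to another, so
no symmetry is needed.

Several tools are borrowed. Revealing information along a random dominating
tree, and passing from a small torus to $\Z^d$ by reflection positivity, come
from the work of Hadas and Peled \cite{HP}, who proved phase coexistence in the
hard-core model at fugacity $C\ln d/d$. Estimating one neighborhood at a time
is the entropy method of Kahn \cite{Kahn}, in the H\"older form used in
\cite{LZ}. Grouping polymers by a container is due to Sapozhenko \cite{Sap}.
Biskup and Koteck\'y \cite{BK} used chessboard estimates to constrain all
translation-invariant states. Our last step is the disagreement argument of van
den Berg \cite{vdB}.

\subsection*{What remains open}
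If inequivalent patterns have free energies within $d^{-d}$ of the maximum,
Theorem~\ref{thm:main} does not decide which of them belong to $\cS$. We also
do not treat finite domains with prescribed boundary patterns, which
\cite{PS20,PS23} do in their range.

\section{Preliminaries}

This section fixes notation and states the known results that we use. We always
assume $\kappa\ge C\ln d$ for a sufficiently large absolute constant $C$. Since
$\kappa\le\lambda_*d\le d$, it follows that $d$ is large,
$q\le1/\lambda_*\le d$ and $\omega\ge d^{-2}$. Each quantity of the form
$e^{-c\kappa}$ below is smaller than any fixed negative power of $d$ that we
need.

\subsection{Spin systems and equilibrium states}
Let $\Delta=2d$. Distances are graph distances. We write $N(U)$ for the set of
vertices with a neighbor in $U$, which may meet $U$, and put
$N[U]=U\cup N(U)$. A set is \emph{$k$-linked} if it is connected when vertices
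at distance at most $k$ are joined. The \emph{defect set} $D_P(\sigma)$
consists of the vertices that do not follow $P$. An edge with no endpoint in
$D_P(\sigma)$ has weight $1$.

For a finite graph $\Lambda$, let
$Z(\Lambda;h)=\sum_\sigma\wt(\sigma)h(\sigma)$ and $Z(\Lambda)=Z(\Lambda;1)$.
We identify events with their indicators. The \emph{pressure} is
$p=\lim|\Lambda|^{-1}\ln Z(\Lambda)$ along growing cubes. A probability measure
on $[q]^{\Z^d}$ is \emph{periodic} if it is invariant under a finite-index
subgroup of translations. For such a measure the limit
\[
 p(\mu)=\lim|\Lambda|^{-1}\bigl(H(\mu|_\Lambda)+\E_\mu\ln\wt(\sigma|_\Lambda)\bigr)
\]
exists, where $H$ is entropy. An \emph{equilibrium state} is a periodic measure
with $p(\mu)=p$.

The following facts hold also in the presence of hard constraints
\cite[Chapters 3 and 4]{Rue}. The functional $p(\mu)$ is at most $p$, and it is
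affine and upper semicontinuous on measures of a given period. Equilibrium
states exist. Each is a \emph{Gibbs state}: given the spins outside a finite
set, the spins inside have probability proportional to the product of the
vertex and edge weights that involve them.

\subsection{The torus}
Let $\ell=d^2$, $L=2\ell$, $T=(\Z/L\Z)^d$ and $n=L^d$. Let $\cL$ and $\cR$ be
the even and odd vertices of $T$. For a vertex $v$, let $v'$ be the endpoint of
a two-step simple random walk from $v$. For $W\subseteq T$ and $m>0$, define
\[
 \partial(W)=\sum_{v\in W}\Pr[v'\notin W],\qquad
 J(m)=\frac{m}{2\Delta L}\min_{j\in[d]}j\,(n/m)^{1/j},
\]
and put $J(0)=0$. Note that
$\partial(W)=\partial(W\cap\cL)+\partial(W\cap\cR)$. The function $J$ is
nondecreasing and concave, hence subadditive. When $n/m\ge e^d$ the minimum is
attained at $j=d$, and $J(m)=m^{1-1/d}/4$. Thus
\begin{equation}\label{eq:J}
 J(m)\ge \frac m{8d^3}\quad(m\le n),\qquad J(m)\ge\frac m{12}\quad(m\le3^d).
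\end{equation}

\begin{lemma}\label{lem:iso}
If $W\subseteq\cL$ or $W\subseteq\cR$, then
$\partial(W)\ge J(\min\{|W|,n/2-|W|\})$. Hence $\partial(W)\ge J(|W|)$ for all
$W\subseteq T$ with $|W|\le n/4$.
\end{lemma}

\begin{proof}
Bollob\'as and Leader \cite{BL} proved that at least $2\Delta J(m)$ edges leave
any set of $m\le n/2$ vertices in the grid $[L]^d$. The same therefore holds in
$T$. Let $W\subseteq\cL$. For $u\in\cR$ put $k_u=|N(u)\cap W|$, and let
$W'=W\cup\{u:k_u\ge d\}$. Then
\[
 \partial(W)=\frac1{\Delta^2}\sum_uk_u(\Delta-k_u)
 \ge\frac1{2\Delta}\sum_u\min\{k_u,\Delta-k_u\}.
\]
The last sum counts the edges leaving $W'$. Since $W'$ contains $W$ and its
complement contains $\cL\setminus W$, the first claim follows. The second
follows by subadditivity.
\end{proof}

A \emph{skeleton} consists of a set $F\subseteq T$, a map $\pi:T\to F$ with
$\pi(x)\in N(x)$, and a forest $\cT$. The forest is the union of a tree with
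vertex set $F\cap\cL$ and a tree with vertex set $F\cap\cR$, and its edges join
vertices at distance at most $4$. Let $\cut(W)$ count the edges of $\cT$ with
exactly one endpoint in $W$.

\begin{lemma}\label{lem:skel}
There is a random skeleton such that $\pi(x)$ is uniform on $N(x)$ for every
$x$, and $\E\cut(W)\le64\,\partial(W)/\Delta$ for every $W\subseteq T$.
\end{lemma}

\begin{proof}
Let $F=\{x:\sum_iix_i\equiv0\pmod d\}$, which has $n/d$ elements. For each $x$
there is exactly one $i\in[d]$ with $x+e_i\in F$. Put $\pi(x)=x+e_i$. The map
$\pi$ is onto $F$ and both parity classes are $2$-linked. So $F\cap\cL$ and
$F\cap\cR$ are $4$-linked, and $\cT$ exists. Now apply a uniformly random
parity-preserving automorphism of $T$. The stabilizer of $x$ is transitive on
$N(x)$, so $\pi(x)$ becomes uniform.

For the second claim we may assume $W\subseteq\cL$. For uniform $v\in\cL$, the
set $W$ separates $v$ from $v'$ with probability $4\partial(W)/n$. Call a step
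$\pm e_i\pm e_j$ with $i\ne j$ diagonal. The step $v'-v$ is diagonal with
probability at least $1/2$, and the diagonal pairs in $\cL$ form one orbit.
So the random image of any such pair is separated with probability at most
$8\partial(W)/n$. The endpoints of an edge of $\cT$ are joined by at most four
diagonal steps, and there are at most $n/d$ edges.
\end{proof}

\subsection{The polymer model}
Consider a finite set of polymers with weights $w(\gamma)\ge0$ and a reflexive,
symmetric incompatibility relation $\not\sim$. For a family $\Gamma$ of
polymers, let $\Xi(\Gamma)$ be the sum of $\prod w(\gamma)$ over its pairwise
compatible subfamilies. Let $\Xi$ be this sum for the family of all polymers.
Put
\[
 \Phi(\Gamma)=\sum_{\Gamma'\subseteq\Gamma}(-1)^{|\Gamma\setminus\Gamma'|}\ln\Xi(\Gamma').
\]
Then $\ln\Xi=\sum_\Gamma\Phi(\Gamma)$, and $\Phi(\Gamma)=0$ unless $\Gamma$ is
nonempty and connected under $\not\sim$.

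\begin{lemma}[\cite{KP}]\label{lem:KP}
Suppose that $b\ge0$ satisfies
$\sum_{\gamma'\not\sim\gamma}w(\gamma')e^{2b(\gamma')}\le b(\gamma)$ for all
$\gamma$. Then for all $\gamma$,
\[
 \sum_{\Gamma\not\sim\gamma}|\Phi(\Gamma)|
 \exp\Bigl(\sum_{\gamma'\in\Gamma}b(\gamma')\Bigr)\le b(\gamma),
\]
where the sum is over families with a member incompatible with $\gamma$.
\end{lemma}

\subsection{Some useful lemmas}

\begin{lemma}[\cite{Fin}]\label{lem:finner}
Let $h_v$ be nonnegative functions of finitely many independent random
variables, each variable being an argument of exactly $\Delta$ of them. Then
$\E\prod_vh_v\le\prod_v(\E h_v^\Delta)^{1/\Delta}$.
\end{lemma}

A \emph{block} is a set $\ell x+\{0,\dots,\ell\}^d$ with $x\in\Z^d$. A
\emph{block event} depends only on the spins in one block. Reflections in the
hyperplanes $x_i\in\ell\Z$ carry a block event $E$ to a copy in every block. On
a torus whose side is a multiple of $2\ell$, let $\widetilde E$ be the event
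that all these copies occur. Every spin system is reflection positive for these
hyperplanes, since given the spins on the fixed set of a reflection the two
halves are independent with mirrored laws. This gives the chessboard estimate.

\begin{lemma}[\cite{FILS}, see also \cite{Bis}]\label{lem:chess}
Consider such a torus with $N$ blocks, and the distribution proportional to
$\wt$. For events $E_1,\dots,E_k$ in distinct blocks,
$\Pr[\bigcap_jE_j]\le\prod_j\Pr[\widetilde E_j]^{1/N}$.
\end{lemma}

\begin{lemma}[\cite{Tim}]\label{lem:timar}
If $Q\subseteq\Z^d$ and its complement are connected, then any two edges
leaving $Q$ are joined by a chain of such edges in which consecutive ones lie
on a common unit square. In particular, their endpoints form a connected set.
\end{lemma}

\section{Spin systems on the torus}

In this section all configurations live on $T$. We use the parameters
\[
 \alpha=\frac\kappa\Delta,\qquad r=\frac{\lambda_*d}\kappa,\qquad
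 \tau=\frac\kappa{1536},\qquad g(m)=\frac{\alpha J(m)}{128}.
\]
The definition of $\kappa$ gives $r\ge1$, $\beta r\ge\kappa$ and
$\alpha=\lambda_*/(2r)\le\lambda_*/2$. By \eqref{eq:J},
\begin{equation}\label{eq:g}
 g(m)\ge m/d^4\quad(m\le n),\qquad g(m)\ge\tau m/\Delta\quad(m\le3^d).
\end{equation}

\subsection{Approximating $Z(T)$}
A \emph{polymer} is a nonempty $2$-linked set $\gamma\subseteq T$ whose
\emph{size} $m(\gamma)=|N(\gamma)|$ is at most $n/4$. Note that
$m(\gamma)\ge\max\{|\gamma|,\Delta\}$. For a ground pattern $P$, let $\Omega_P$
be the set of configurations for which every $2$-linked component of
$D_P(\sigma)$ is a polymer. Put $Z_P=Z(T;\Omega_P)$. Our first goal is to show
that these sets carry almost all the weight.

\begin{lemma}\label{lem:cover}
The configurations outside $\bigcup_P\Omega_P$ have total weight at most
$\omega^{n/2}e^{-\eps^2n}$.
\end{lemma}

To prove this, we let each even vertex read a pattern from the list $\psi$ of
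spins of its neighbors. Let $c_i(\psi)$ count the entries $j$ of $\psi$ with
$A_{ij}<1$, and define
\[
 X(\psi)=\{i:c_i(\psi)<r\},\qquad Y(\psi)=X(\psi)^\perp.
\]
Then $(Y(\psi)^\perp,Y(\psi))$ is a pattern and
$X(\psi)\subseteq Y(\psi)^\perp$.

Fix a ground pattern $P=(X_0,Y_0)$ and a set $U\subseteq\cL$. Let $\cC(P,U)$ be
the set of configurations in which all of $N[\cL\setminus U]$ follows $P$. For
such a configuration, the \emph{label} of $v\in\cL$ is
$Y_v=Y(\sigma|_{N(v)})$ if $v\in U$, and $Y_v=Y_0$ otherwise. Labels depend
only on the odd spins. Let $M_v$ count the neighbors of $v$ with spin outside
$Y_v$, and let $W_j=\{v\in\cL:j\in Y_v\}$. Put
\[
 M=\sum_{v\in\cL}M_v,\qquad
 R=\sum_{v\in\cL}\E|Y_v\setminus Y_{v'}|=\sum_{j\in[q]}\partial(W_j).
\]
Finally, let $B$ count the $v\in\cL$ for which $\sigma_v\notin Y_v^\perp$ or
$(Y_v^\perp,Y_v)$ is not a ground pattern.

\begin{lemma}\label{lem:moment}
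For every ground pattern $P$ and every $U\subseteq\cL$,
\[
 \sum_{\sigma\in\cC(P,U)}\wt(\sigma)\exp\Bigl(\frac\alpha4(R+M)+\eps B\Bigr)
 \le\omega_P^{n/2-|U|}\bigl(\omega e^{\eps^2}\bigr)^{|U|}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Apply Lemma~\ref{lem:moment} with $U=\cL$. Outside a set of weight at most
$\omega^{n/2}e^{-\eps^2n}$, we have $\frac\alpha4(R+M)+\eps B\le2\eps^2n$. Then
$R+M\le\eps n$ and $B\le2\eps n$.

Let $Y^*=\{j:|W_j|>n/4\}$. By Lemma~\ref{lem:iso} and \eqref{eq:J}, at most
$8d^3R$ vertices have a label other than $Y^*$. So, with at most $9d^3\eps n$
exceptions, a vertex $v\in\cL$ has $Y_v=Y^*$ and $M_v=0$ and is not counted by
$B$. In particular $P^*=((Y^*)^\perp,Y^*)$ is a ground pattern. Every vertex of
$D_{P^*}(\sigma)$ is within distance $1$ of an exception. Thus
$|N(D_{P^*}(\sigma))|\le9\Delta(\Delta+1)d^3\eps n\le n/4$, and
$\sigma\in\Omega_{P^*}$.
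\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
We will use several times that $x-y\le xe^{-y}$ for $0\le x\le1$ and $y\ge0$.

\smallskip\noindent
a) \emph{Averaging over skeletons.} For a skeleton, put $S_u=Y_{\pi(u)}$ for
$u\in\cR$, put $K=\sum_j\cut(W_j)$, and define
\[
 \Psi=\frac\alpha\Delta\sum_{v\in\cL}\sum_{u\in N(v)}
 \Bigl(|Y_v\setminus S_u|-\frac12|S_u\setminus Y_v|\Bigr)
 +\frac\alpha2M-\frac\kappa4\sum_{u\in\cR}\one[\sigma_u\notin S_u]
 -\frac{\kappa K}{256}.
\]
Fix $\sigma$ and take the random skeleton of Lemma~\ref{lem:skel}. The two-step
walk is symmetric, so the first term has mean $\alpha R/2$. The third has mean
$-\alpha M/4$, and the fourth has mean at least $-\alpha R/4$. By Jensen's
inequality, $e^{\alpha(R+M)/4}\le\E e^\Psi$. It therefore suffices to bound
$\sum_\sigma\wt(\sigma)e^{\Psi+\eps B}$ for a fixed skeleton.

We split this sum according to the labels $\theta=(Y_v)_{v\in F\cap\cL}$. They
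determine $K=K(\theta)$ and all the sets $S_u$. In b) and c) we fix $\theta$,
keep these values in $\Psi$, and extend the sum to all of $\cC(P,U)$.

\smallskip\noindent
b) \emph{The even spins.} Let $v\in U$, $\psi=\sigma|_{N(v)}$, $X=X(\psi)$ and
$Y=Y(\psi)$. We have $\prod_uA_{i\psi_u}\le e^{-\kappa c_i/r}$. This is at most
$1-c_i/(2r)$ for $i\in X$, by convexity, and at most $e^{-\kappa}$ for
$i\notin X$. Each entry of $\psi$ outside $Y$ is counted by $c_i$ for some
$i\in X$, so $\sum_{i\in X}c_i\ge M_v$. Hence
\[
 \sum_i\lambda_ie^{\eps\one[i\notin Y^\perp]}\prod_uA_{i\psi_u}
 \le\lambda(X)+2e^{-\kappa}(1-\lambda(X))-\alpha M_v
 \le\bigl(\lambda(Y^\perp)+2e^{-\kappa}\bigr)e^{-\alpha M_v}.
\]
Let $a(Y)$ be $\lambda(Y^\perp)+2e^{-\kappa}$, multiplied by $e^\eps$ if
$(Y^\perp,Y)$ is not a ground pattern. After summing over the even spins, the
contribution of $\theta$ is at most
\[
 e^{-\kappa K(\theta)/256}\;\E\prod_{v\in\cL}h_v(\sigma|_{N(v)}),
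\]
where the odd spins are independent with law $\lambda$. For $v\in U$, with
$Y=Y(\psi)$, the function $h_v\ge0$ is given by
\[
 h_v(\psi)^\Delta=\prod_{u\in N(v)}a(Y)\exp\Bigl(\alpha|Y\setminus S_u|
 -\frac\alpha2|S_u\setminus Y|-\frac\kappa2\one[\psi_u\notin Y]
 -\frac\kappa4\one[\psi_u\notin S_u]\Bigr).
\]
Here the third term of $\Psi$ has been shared equally among the neighbors of
$u$. For $v\notin U$ we use the same formula with $Y=Y_0$ and with
$\lambda(X_0)\one[\psi_u\in Y_0]$ in place of $a(Y)$.

\smallskip\noindent
c) \emph{The odd spins.} We bound each $\E h_v^\Delta$ in order to apply
Lemma~\ref{lem:finner}. For $v\notin U$, it is a product over $u\in N(v)$ of
factors at most
\[
 \lambda(X_0)\Bigl(\lambda(Y_0)-\frac{\lambda_*}2|Y_0\setminus S_u|\Bigr)
 e^{\alpha|Y_0\setminus S_u|}\le\omega_P.
\]
For $v\in U$, sum over the possible values $Y$ of $Y(\psi)$, and for each $Y$
drop the condition $Y(\psi)=Y$. The factor for $u$ is then at most
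\[
 a(Y)\bigl(\lambda(Y\cap S_u)+e^{-\kappa/4}\bigr)
 e^{\alpha|Y\setminus S_u|-\alpha|S_u\setminus Y|/2}.
\]
We have $\lambda(Y\cap S_u)\le\lambda(Y)e^{-2\alpha|Y\setminus S_u|}$ and
$2\alpha q\le1$. So this factor is at most
\[
 a(Y)\bigl(\lambda(Y)+3e^{-\kappa/4}\bigr)e^{-\alpha|Y\triangle S_u|/2}
 \le\bigl(\omega+4e^{-\kappa/4}\bigr)e^{-\alpha|Y\triangle S_u|/2}.
\]
The last step uses that a pattern which is not a ground pattern has weight
below $e^{-\eps}\omega$. Suppose the spin $j$ lies in $k_j$ of the sets $S_u$
with $u\in N(v)$. Then by convexity,
\[
 \sum_{Y\subseteq[q]}\prod_{u\in N(v)}e^{-\alpha|Y\triangle S_u|/2}
 =\prod_{j\in[q]}\bigl(e^{-\alpha k_j/2}+e^{-\alpha(\Delta-k_j)/2}\bigr)
 \le(1+e^{-\kappa/2})^q.
\]
Thus $(\E h_v^\Delta)^{1/\Delta}\le\omega e^{\eps^2/2}$ for $v\in U$, and
Lemma~\ref{lem:finner} gives
\[
 \E\prod_vh_v\le\omega_P^{n/2-|U|}\bigl(\omega e^{\eps^2/2}\bigr)^{|U|}.
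\]

\smallskip\noindent
d) \emph{The labels.} The number $K(\theta)$ is the sum of
$|\theta_v\triangle\theta_w|$ over the edges $vw$ of the tree on $F\cap\cL$.
Root this tree outside $U$ if possible, and sum over the labels from the leaves
to the root. Labels outside $U$ are fixed, so
\[
 \sum_\theta e^{-\kappa K(\theta)/256}\le(1+e^{-\kappa/256})^{q|U|},
\]
with an extra factor $2^q$ if $F\cap\cL\subseteq U$. In that case
$|U|\ge n/(2\Delta)$, because $F\cap\cL$ dominates $\cR$. In both cases the sum
is at most $e^{\eps^2|U|/2}$, which proves the lemma.
\end{proof}

\subsection{Approximating $Z_P$}
Fix a ground pattern $P$. Two polymers are compatible if their distance exceeds
$2$, and
\[
 w(\gamma)=\omega_P^{-n/2}\sum_{\sigma:\,D_P(\sigma)=\gamma}\wt(\sigma).
\]
The spins outside $N[\gamma]$ cancel from this ratio, since all their edges
have weight $1$. Compatible polymers have disjoint sets $N[\gamma]$. So, as in
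\cite{LLLM}, the configurations whose defect components are
$\gamma_1,\dots,\gamma_k$ have total weight
$\omega_P^{n/2}\prod_jw(\gamma_j)$. In particular $Z_P=\omega_P^{n/2}\Xi$.
Write $m(\Gamma)=\sum_{\gamma\in\Gamma}m(\gamma)$ and define
\begin{equation}\label{eq:f}
 f_P=\frac12\ln\omega_P+\frac1n\sum_{\Gamma:\,m(\Gamma)\le L/4}\Phi(\Gamma).
\end{equation}

\begin{lemma}\label{lem:free}
For every ground pattern $P$, we have $\ln Z_P\le nf_P+1$ and $f_P\le p+1/n$.
\end{lemma}

\begin{proof}
At most $2\Delta^2m(\gamma)$ vertices are within distance $2$ of $\gamma$. By
Lemma~\ref{lem:poly} below and \eqref{eq:g}, the hypothesis of
Lemma~\ref{lem:KP} holds with $b(\gamma)=g(m(\gamma))$. Apply its conclusion to
each one-vertex polymer. Since $g$ is nondecreasing and subadditive, and
$g(\Delta)\le d$, we obtain
\begin{equation}\label{eq:tail}
 \frac1n\sum_{\Gamma:\,m(\Gamma)>t}|\Phi(\Gamma)|\le d\,e^{-g(t)}\qquad(t>0).
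\end{equation}
For $t=L/4$ the right side is at most $de^{-\tau d/4}\le1/n$. This gives the
first claim.

Now let $T'$ be a torus whose side is a large multiple of $L$, and keep only
its polymers of size at most $L/4$. Such a polymer, or a connected family with
$m(\Gamma)\le L/4$, has diameter at most $L/2$. Its neighborhood therefore does
not wrap around either torus. Up to even translations, these objects and their
weights are the same in $T$ and $T'$. So Lemma~\ref{lem:KP} applies on $T'$
with the same function $b$. The families with $m(\Gamma)\le L/4$ contribute the
same amount per vertex as in \eqref{eq:f}, and the others contribute at most
$1/n$ per vertex in absolute value. Hence $\ln Z(T')\ge|T'|(f_P-1/n)$.
Deleting edges to turn $T'$ into a cube cannot decrease $Z$, so
$p\ge f_P-1/n$.
\end{proof}

\begin{lemma}\label{lem:poly}
For every $x\in T$, we have
$\sum_{\gamma\ni x}w(\gamma)e^{3g(m(\gamma))}\le d^{-10}$.
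\end{lemma}

\begin{proof}
a) \emph{Polymers in a fixed container.} Let $U\subseteq T$, and suppose that
$D_P(\sigma)=\gamma$ and $N[\gamma]\subseteq U$. Then
$\sigma\in\cC(P,U\cap\cL)$. Put $W=N(\gamma)\cap\cL$.

If $v\in\cL\setminus W$, then all neighbors of $v$ have spins in $Y_0$. So
$X(\sigma|_{N(v)})\supseteq X_0$, and $Y_v\subseteq Y_0$. If $v\in W$, then some
neighbor has a spin outside $Y_0$, so $Y_v\not\subseteq Y_0$ or $M_v\ge1$. It
follows that $\partial(W)\le R+M$. By Lemma~\ref{lem:moment} and
$\omega\le e^\eps\omega_P$,
\[
 \sum_{\gamma:\,N[\gamma]\subseteq U}w(\gamma)
 e^{\alpha\partial(N(\gamma)\cap\cL)/4}\le e^{2\eps|U|}.
\]
The same holds with $\cR$ in place of $\cL$. The Cauchy--Schwarz inequality
gives
\begin{equation}\label{eq:container}
 \sum_{\gamma:\,N[\gamma]\subseteq U}w(\gamma)e^{\alpha\partial(N(\gamma))/8}
 \le e^{2\eps|U|}.
\end{equation}

\smallskip\noindent
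b) \emph{Counting containers.} Fix a skeleton and a size $m$. The \emph{trace}
of a polymer $\gamma\ni x$ of size $m$ is $S=N(\gamma)\cap F$. It contains
$\pi(\gamma)$. So it is $4$-linked and contains $\pi(x)$, and the set $U(S)$ of
vertices within distance $2$ of $S$ contains $N[\gamma]$. Also $|S|\le m$,
$|U(S)|\le2\Delta^2m$ and $\cut(S)=\cut(N(\gamma))$.

We find $S$ by a search from $\pi(x)$. At each step, examine a new vertex of
$F$ within distance $4$ of a known element of $S$. Give priority to
$\cT$-neighbors of known elements, and break ties in a fixed order. Guess that
the vertex is in $S$ if it is such a $\cT$-neighbor, and that it is not in $S$
otherwise. The search finds all of $S$ in at most $2\Delta^4m$ steps, and the
set of steps with a wrong guess determines $S$.

Wrong guesses of the first kind use distinct edges counted by $\cut(S)$. Each
wrong guess of the second kind starts a new component of the induced forest
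$\cT[S]$. Every such component, except a whole tree of $\cT$, has its own edge
counted by $\cut(S)$. So there are at most $2\cut(S)+2$ wrong guesses. With
$y=e^{-\kappa/2048}$, summing over the possible traces gives
\begin{equation}\label{eq:trace}
 \sum_Se^{-\kappa\cut(S)/1024}\le y^{-2}(1+y)^{2\Delta^4m}
 \le e^{\kappa/1024+\eps m}.
\end{equation}

\smallskip\noindent
c) \emph{Summation.} By Lemmas~\ref{lem:iso} and~\ref{lem:skel} and Jensen's
inequality, a polymer of size $m$ satisfies
\[
 e^{8g(m)}\le e^{\alpha\partial(N(\gamma))/16}
 \le\E\exp\Bigl(\frac\alpha8\partial(N(\gamma))
 -\frac\kappa{1024}\cut(N(\gamma))\Bigr).
\]
Multiply by $w(\gamma)$ and sum. For each skeleton, group the polymers by their
trace and apply \eqref{eq:container} to $U(S)$, followed by \eqref{eq:trace}.
This gives
\[
 \sum_{\gamma\ni x:\,m(\gamma)=m}w(\gamma)
 \le\exp\Bigl(-8g(m)+\frac\kappa{1024}+5\eps\Delta^2m\Bigr)\le e^{-4g(m)}.
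\]
The last step uses $m\ge\Delta$ and \eqref{eq:g}. Finally,
\[
 \sum_{\Delta\le m\le n/4}e^{-g(m)}
 \le2\Delta e^{-\tau}+ne^{-\tau3^d/\Delta}\le d^{-10}.\qedhere
\]
\end{proof}

\subsection{Regular vertices}
Let $P=(X,Y)$ be a ground pattern. A vertex $x$ is \emph{$P$-regular} if, for
every $v\in N[x]$, the set of spins on $N(v)$ is exactly $Y$ when $v$ is even
and exactly $X$ when $v$ is odd. It is \emph{irregular} if it is not
$P$-regular for any ground pattern. These properties depend only on the spins
within distance $2$ of $x$. A $P$-regular vertex follows $P$ and determines
$P$, and adjacent regular vertices have the same pattern. Call a set
\emph{separated} if its points are at mutual distance at least $9$.

\begin{lemma}\label{lem:torus}
Let $S\subseteq T$ be separated with $2^d\le|S|\le d2^d$, and let $P$ be a
ground pattern. Then
\begin{align*}
 Z(T;\text{every }x\in S\text{ is irregular})&\le e^{pn-\tau|S|},\\
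 Z(T;\text{every }x\in S\text{ is $P$-regular})&\le e^{nf_P+1}+e^{pn-\tau|S|}.
\end{align*}
\end{lemma}

\begin{proof}
Fix a ground pattern $Q$ and sample $\sigma\in\Omega_Q$ with probability
proportional to its weight. We first show that
\begin{equation}\label{eq:noreg}
 \Pr[\text{no }x\in S\text{ is $Q$-regular}]\le e^{-2\tau|S|}.
\end{equation}
Let $S'$ be a set of at most $|S|$ vertices at mutual distance at least $3$. A
polymer containing $j$ of them has size at least $j\Delta$, so
$g(m(\gamma))\ge\tau j$ by \eqref{eq:g}. A given compatible family occurs among
the defect components with probability at most $\prod w(\gamma)$. Summing over
the possible families of components that meet $S'$, and using
Lemma~\ref{lem:poly}, we get
\[
 \Pr[S'\subseteq D_Q(\sigma)]\le e^{-3\tau|S'|}\prod_{x\in S'}
 \Bigl(1+\sum_{\gamma\ni x}w(\gamma)e^{3g(m(\gamma))}\Bigr)
 \le(2e^{-3\tau})^{|S'|}.
\]
Thus $j$ given points of $S$ are all within distance $3$ of a defect with
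probability at most $(4\Delta^3e^{-3\tau})^j$.

Given the defect set, the spins at distance at least $2$ from it are
independent, with law $\lambda$ conditioned on following $Q$. So the points of
$S$ at distance at least $4$ from it fail to be $Q$-regular independently, each
with probability at most $(\Delta+1)q(1-\lambda_*)^\Delta\le e^{-\kappa}$. The
left side of \eqref{eq:noreg} is therefore at most
$(4\Delta^3e^{-3\tau}+e^{-\kappa})^{|S|}\le e^{-2\tau|S|}$.

By Lemma~\ref{lem:free}, $Z_Q\le e^{pn+2}$. Taking $Q$ dominant shows also that
$\omega^{n/2}\le e^{pn+2}$. There are at most $2^d$ patterns. By
Lemma~\ref{lem:cover} and \eqref{eq:noreg}, the first weight in the statement
is at most
\[
 e^{pn+2}\bigl(e^{-\eps^2n}+2^de^{-2\tau|S|}\bigr)\le e^{pn-\tau|S|}.
\]
For the second weight, use the same bounds for $Q\ne P$, and use
$Z_P\le e^{nf_P+1}$ for $Q=P$.
\end{proof}

\section{Equilibrium states on the lattice}

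We now work on $\Z^d$, with the parameters and the notion of regularity of the
previous section.

\subsection{From the torus to the lattice}
Call a finite set $S\subseteq\Z^d$ \emph{sparse} if it is separated and has at
most $d$ points in every translate of $\{0,\dots,\ell\}^d$. Let $I(\sigma)$ be
the set of irregular vertices.

\begin{lemma}\label{lem:sparse}
For every equilibrium state $\mu$ and every sparse set $S$,
$\mu(S\subseteq I(\sigma))\le e^{-\tau|S|/2}$.
\end{lemma}

\begin{proof}
Translate $S$ by a uniform vector modulo $\ell$. A given point lands within
distance $4$ of a hyperplane $x_i\in\ell\Z$ with probability at most
$9d/\ell\le1/2$. Translates of equilibrium states are equilibrium states, and
irregularity is translation invariant. So we may assume that at least half the
points of $S$ are at distance at least $5$ from all these hyperplanes. Discard
the other points.

Suppose a block contains $j\ge1$ of the remaining points, and let $E$ be the
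event that they are all irregular. Their reflections in $T$ form a separated
set of $2^dj$ points. By Lemma~\ref{lem:torus},
$Z(T;\widetilde E)\le e^{pn-\tau2^dj}$. Now apply Lemma~\ref{lem:transfer}
below.
\end{proof}

\begin{lemma}\label{lem:transfer}
For a block event $E$, put $\zeta(E)=(e^{-pn}Z(T;\widetilde E))^{1/2^d}$. For
every equilibrium state $\mu$ and all events $E_1,\dots,E_k$ in distinct
blocks, $\mu(\bigcap_jE_j)\le\prod_j\zeta(E_j)$.
\end{lemma}

\begin{proof}
Write $E=\bigcap_jE_j$ and $\zeta=\prod_j\zeta(E_j)$. Translate by a period of
$\mu$ in $L\Z^d$ so that the blocks lie in $\{0,\dots,a\}^d$, where $a$ is a
multiple of $L$ and $\mu$ is invariant under $a\Z^d$. For a large integer $N$,
let $\Lambda=\{0,\dots,Na\}^d$. Fix $t>0$ and put
\[
 h=\prod_{x\in\{0,\dots,N-1\}^d}(1+t\one_{E+ax}).
\]
All error terms below refer to $N\to\infty$. By Jensen's inequality and
$p(\mu)=p$,
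\begin{equation}\label{eq:var}
\begin{split}
 \ln Z(\Lambda;h)&\ge H(\mu|_\Lambda)+\E_\mu\ln\wt(\sigma|_\Lambda)+\E_\mu\ln h\\
 &=N^d\bigl(a^dp+\mu(E)\ln(1+t)+o(1)\bigr).
\end{split}
\end{equation}

The torus $T'$ of side $2Na$ consists of $2^d$ reflected copies of $\Lambda$.
Let $h'$ be the product of the corresponding copies of $h$. Choose the spins on
the faces of $\Lambda$ that contribute most to $Z(\Lambda;h)$. Reflect them to
all copies and fill in the interiors freely. All vertex and edge weights are at
most $1$, so counting the shared faces only once does not decrease the weight.
Hence
\begin{equation}\label{eq:glue}
 \ln Z(T';h')\ge2^d\ln Z(\Lambda;h)-o(N^d).
\end{equation}
The same argument with $h=1$, together with deletion of edges for the upper
bound, gives $\ln Z(T')=(p+o(1))|T'|$.

Next we claim that
$Z(T';\widetilde E_j)\le Z(T;\widetilde E_j)^{|T'|/n}$. Consider a direction in
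which the torus has length $sL$. Let $V$ be the transfer matrix across a slab of
thickness $\ell$, with the events imposed and with square roots of the weights
on its two faces. The partition function is
$\operatorname{tr}\bigl((VV^{\mathsf T})^s\bigr)
\le\bigl(\operatorname{tr}VV^{\mathsf T}\bigr)^s$. This reduces the length to
$L$. Doing so in each direction proves the claim.

The factor for $E_j$ in Lemma~\ref{lem:chess} on $T'$ is therefore at most
$\zeta(E_j)+o(1)$. Expand the product $h'$ and apply that lemma to each term.
This gives
\[
 Z(T';h')\le Z(T')\,(1+t\zeta+o(1))^{(2N)^d}.
\]
Comparing with \eqref{eq:var} and \eqref{eq:glue}, we get
$\mu(E)\ln(1+t)\le\ln(1+t\zeta)$. Divide by $t$ and let $t\to0$.
\end{proof}

\subsection{The phase of a configuration}
Let $I\subseteq\Z^d$. A \emph{hull} of $I$ is a finite connected component of
$N[I]$, together with all vertices that this component separates from infinity.
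Call $I$ \emph{tame} if all components of $N[I]$ are finite and every vertex
lies in finitely many hulls.

\begin{lemma}\label{lem:tame}
Let $I$ be a random set with $\Pr[S\subseteq I]\le(2e^{-\tau/2})^{|S|}$ for all
sparse $S$. Then $I$ is almost surely tame, and each vertex lies in a hull with
probability at most $e^{-\tau/4}$.
\end{lemma}

\begin{proof}
Let $s=d^4$ and $k\ge1$. Suppose that a path in $N[I]$ leads from $x_0$ to
distance $k(s+1)$. Let $x_{i+1}$ be the vertex following the last visit of the
path to the ball of radius $s$ around $x_i$. This defines $x_0,\dots,x_k$, with
consecutive distances $s+1$ and mutual distances greater than $s$.

Apply the same procedure with radius $10$ to the part of the path from $x_i$ to
$x_{i+1}$, and keep the first $d$ points. Move each of them by at most one step
into $I$. The resulting $d$ points are separated and lie within distance $11d$
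of $x_i$. Since $s-22d>d\ell$, all $kd$ points form a sparse set.

There are at most
$\bigl((2s+3)^d\Delta^{11d}(\Delta+1)^d\bigr)^k\le d^{20dk}$ choices for this
set. So the path exists with probability at most
$(2d^{20}e^{-\tau/2})^{dk}\le e^{-\tau k}$. In particular, all components are
almost surely finite.

If a hull contains $x$, then its component contains $x+je_1$ and $x-j'e_1$ for
some $j,j'\ge0$. The component of $x+je_1$ thus reaches distance $j$. The
expected number of hulls containing $x$ is therefore at most
\[
 (s+1)\Bigl(2(\Delta+1)e^{-\tau/2}+\sum_{k\ge1}e^{-\tau k}\Bigr)
 \le e^{-\tau/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sea}
If $I$ is tame, then some vertex lies in no hull. Moreover, there is a
connected set $G$, disjoint from $I$, that contains all such vertices and whose
complement has only finite $2$-linked components.
\end{lemma}

\begin{proof}
Every hull is connected and has a connected complement. Two hulls are nested or
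at distance at least $2$. Indeed, if neither component lies in the hull of the
other, then the closed neighborhood of one hull is connected and avoids the
other component, so it lies outside the other hull. By tameness, every hull
lies in a maximal one.

For a maximal hull $Q$, let $Q^*$ be the set of endpoints of the edges leaving
$Q$. It is connected by Lemma~\ref{lem:timar}. The outer endpoint of such an
edge lies in no hull. In particular it is not in $N[I]$, so $Q^*$ avoids $I$.

Let $G$ consist of the vertices in no hull and all the sets $Q^*$. A path
crossing a maximal hull $Q$ can be rerouted through $Q^*$, so $G$ is connected.
Its complement is the union of the finite sets $Q\setminus Q^*$, which are at
mutual distance greater than $2$.
\end{proof}

If $I(\sigma)$ is tame, then all vertices of $G$ are regular with the same
pattern. We call this pattern the \emph{phase} of $\sigma$. It is the pattern
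of any vertex outside all hulls, so it is invariant under parity-preserving
automorphisms. By Lemmas~\ref{lem:sparse} and~\ref{lem:tame}, it is almost
surely defined in every equilibrium state.

\begin{lemma}\label{lem:unique}
For each ground pattern $P$, at most one equilibrium state has phase $P$ almost
surely. If it exists, it is an extremal Gibbs state.
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'$ be independent samples from two such states $\mu,\mu'$.
Subsets of sparse sets are sparse. So by Lemma~\ref{lem:sparse}, the set
$I=I(\sigma)\cup I(\sigma')$ satisfies the hypothesis of
Lemma~\ref{lem:tame}. Take $G$ from Lemma~\ref{lem:sea}. A vertex outside the
hulls of $I$ is outside those of $I(\sigma)$ and of $I(\sigma')$. Hence all of
$G$ is $P$-regular in both samples. It follows that
$D=D_P(\sigma)\cup D_P(\sigma')$ almost surely has only finite $2$-linked
components.

Fix a finite set $\Lambda$. Let $K$ be the union of the $2$-linked components
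of $D\cup\Lambda$ that meet $\Lambda$. It is finite. Exchange $\sigma$ and
$\sigma'$ on $N[K]$. This preserves $D$ and $K$, so it is an involution.

An edge leaving $N[K]$ has its endpoints at distances $1$ and $2$ from $K$, so
neither is in $D$. It has weight $1$ in both samples, before and after the
exchange. All other weights are only exchanged or kept. Applying the Gibbs
property for each possible value of $K$, we see that the involution preserves
$\mu\otimes\mu'$. Hence $\mu$ and $\mu'$ agree on $\Lambda$, and so
$\mu=\mu'$.

The almost sure property of $D$ persists if $\mu'$ is replaced by any Gibbs
state that is absolutely continuous with respect to $\mu$. Every such state
therefore equals $\mu$, and $\mu$ is extremal.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cS$ be the set of $P$ for which the state in Lemma~\ref{lem:unique}
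exists, and call this state $\mu_P$. These states are distinct, since their
phases differ.

a) Let $\mu$ be an equilibrium state. Conditioning on the phase writes $\mu$ as
a finite mixture of periodic measures. Since $p(\cdot)$ is affine and at most
$p$, each of them is an equilibrium state, and so equals some $\mu_P$. In
particular $\cS$ is nonempty. Conversely, every mixture of the $\mu_P$ is an
equilibrium state.

b) Invariance follows from uniqueness. By Lemmas~\ref{lem:sparse}
and~\ref{lem:tame}, every vertex $x$ satisfies
\begin{equation}\label{eq:reg}
 \mu_P(x\text{ is $P$-regular})\ge1-e^{-\tau/4}.
\end{equation}

c) A symmetry of the spin system, or an odd translation, takes $\mu_P$ to an
equilibrium state whose phase is the image of $P$. So $\cS$ is a union of
equivalence classes.

Let $P\in\cS$ and $x=(5,\dots,5)$. Apply Lemma~\ref{lem:transfer} to the event
that $x$ is $P$-regular. The reflections preserve parity, so \eqref{eq:reg} and
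Lemma~\ref{lem:torus} give
\[
 2^{-2^d}\le e^{n(f_P-p)+1}+e^{-\tau2^d}.
\]
Together with Lemma~\ref{lem:free}, this yields
\[
 p-\frac{2^d+1}n\le f_P\le\max_Qf_Q\le p+\frac1n.
\]
Since $n=2^dd^{2d}$, we have $(2^d+2)/n\le d^{-d}$.
\end{proof}

\section{Colorings and the Widom--Rowlinson model}

It remains to identify $\cS$ in the two examples.

\begin{proof}[Proof of Theorem~\ref{thm:col}]
Here $\lambda_*=1/q$, $\beta=\infty$ and $\kappa=d/q$. The hypothesis of
Theorem~\ref{thm:main} follows from $d\ge Cq\ln q$ with a larger constant. The
patterns are the pairs $(X,[q]\setminus X)$, with weight $|X|(q-|X|)/q^2$. A
pattern that is not dominant has weight at most
$\omega-q^{-2}<e^{-\eps}\omega$. So the ground patterns are those with
$|X|\in\{\lfloor q/2\rfloor,\lceil q/2\rceil\}$. They are all equivalent, so
all belong to $\cS$.
\end{proof}

The antiferromagnetic Potts model at inverse temperature $\beta$ has the same
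patterns. It therefore has one extremal equilibrium state for each such $X$,
and no others, if in addition $\beta\ge Cq\ln^2d/d$.

\begin{proof}[Proof of Theorem~\ref{thm:WR}]
For large $d$, Theorem~\ref{thm:main} applies to all $z\in[k-2,k-1]$. Up to a
common factor, the crystal patterns have weight $1+kz$ and the demixed patterns
have weight $(1+z)^2$.

At $z=k-2$ these weights agree, and we compare the free energies. Constants
below may depend on $k$. Let $\rho=1/(1+z)$. In either kind of pattern, a
vertex that follows the pattern and is adjacent to exactly one defect keeps a
fraction $\rho$ of its activity. For a crystal pattern, a one-vertex polymer
has weight $kz\rho^\Delta$ on the empty sublattice and $0$ on the other. For a
demixed pattern, it has weight $(k-1)\frac z{1+z}\rho^\Delta=z\rho^\Delta$ on
both.

Since $\tau$ is of order $d$, by \eqref{eq:tail} there is a constant integer
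$s$ such that the families with $m(\Gamma)>s\Delta$ contribute at most
$\rho^{2\Delta}$ to $f_P$. Two vertices have at most two common neighbors. So a
polymer of size at most $s\Delta$ has at most $s$ vertices, and its weight is
$O(\rho^{\Delta|\gamma|})$. There are $d^{O(1)}n$ connected families with
$m(\Gamma)\le s\Delta$. Each subfamily $\Gamma'$ of one of them has
$\ln\Xi(\Gamma')=\sum_{\gamma\in\Gamma'}w(\gamma)+O(\rho^{2\Delta})$. The
linear terms cancel in $\Phi(\Gamma)$ when $|\Gamma|\ge2$. Therefore
\[
 f_{\mathrm{crystal}}-f_{\mathrm{demixed}}
 =\tfrac12(k-2)z\rho^\Delta+O\bigl(d^{O(1)}\rho^{2\Delta}\bigr)>d^{-d}.
\]
By part c) of Theorem~\ref{thm:main}, $\cS$ consists of the two crystal
patterns.

For each $P$, the set of $z\in[k-2,k-1]$ with $P\in\cS$ is closed. Indeed,
along a convergent sequence of such $z$, any weak limit of the states $\mu_P$
is an equilibrium state, by upper semicontinuity and the continuity of the
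pressure. By \eqref{eq:reg}, in this limit the set of spins on $N(0)$ is the
second set of $P$ with probability at least $3/4$. This event has probability
at most $1/4$ under any $\mu_Q$ with $Q\ne P$. So $P\in\cS$ at the limit point.

The closed sets for the crystal and the demixed patterns cover $[k-2,k-1]$. The
first contains $k-2$. The second contains $k-1$, where the crystal patterns are
not ground patterns. So they meet at some $z_d>k-2$, and there $|\cS|=k+2$. At
$z_d$ both kinds are ground patterns, which forces $z_d=k-2+O(d^{-10})$.
\end{proof}

\end{document}
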